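\documentclass[prl,onecolumn,amsmath,amssymb]{revtex4}
\renewcommand{\section}[1]{{\par\medskip\it #1.---}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\la{\langle}
\def\ra{\rangle}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\D{\mathcal{E}}
\def\J{\mathcal{J}}
\def\one{\mathbf{1}}

\begin{document}

\title{Temperature-dependent heat conduction exponent in a disordered
Fermi-Pasta-Ulam chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the exponent in the law $\kappa\sim N^\alpha$ for the
conductivity of a disordered Fermi-Pasta-Ulam (FPU) chain can change with
temperature. Simulations with random masses [Phys. Rev. E {\bf 78}, 061136
(2008)] gave $\alpha=1/3$ and no transition. We allow, in addition, Gaussian
disorder in the harmonic couplings, and include arbitrarily rare collisions
that conserve momentum and energy. For the Green-Kubo conductivity we prove
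that $\alpha=T/(T+T_g)$ exactly when $T\le T_g/3$, where $T_g$ is proportional
to the variance of the couplings, and that $1/4\le\alpha\le1/2$ at all higher
temperatures. Any nonzero variance therefore produces a finite-temperature
transition in the exponent. With mass disorder alone $T_g=0$, and the
conductivity diverges at least as $N^{1/4-o(1)}$ at every temperature.
\end{abstract}

\maketitle

One-dimensional chains that conserve momentum are expected to violate
Fourier's law \cite{LLP03}. At a fixed temperature difference, the current
through $N$ particles and the resulting conductivity behave as
\be
J\sim N^{\alpha-1},\qquad \kappa\sim N^{\alpha}.
\ee
What is known about $\alpha$ in ordered chains falls into three groups:
(1) hydrodynamic theories give $1/3$ generically, and $1/2$ for even potentials
at zero pressure \cite{hydro}; (2) kinetic theory and the largest simulations
of the quartic FPU chain give $2/5$ \cite{LS08,LLP26}; (3) with a noise that
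respects the conservation laws, it is proved that the Green-Kubo exponent is
$1/2$ for harmonic springs, at most $1/2$ when $V''$ is bounded above and away
from zero \cite{BBO}, and between $1/4$ and $1/2$ for a related model with
exponential interactions \cite{BG14}. None of these values depends on
temperature.

Whether disorder changes this has been debated. Li, Zhao and Hu \cite{LZH01}
reported that the FPU chain with random masses becomes a normal conductor when
it is cooled. Dhar and Saito \cite{DS08} went to much longer chains and
explained that observation as a crossover. They concluded that $\alpha=1/3$ at
all temperatures, with disorder affecting only the prefactor. Broad disorder is
known to alter the exponent of harmonic chains \cite{AOI18}, but there the
temperature plays no role. Temperature-dependent exponents have been fitted in
simulations of ordered double-well chains \cite{dw}, where they are hard to
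separate from finite-size effects. On the rigorous side, lower bounds for
nonlinear chains with momentum-conserving noise were listed as an open problem
in \cite{open}.

Here we take the Hamiltonian of \cite{DS08}, let its harmonic couplings be
random as well, and add conservative collisions. We prove upper and lower
bounds on the Green-Kubo conductivity at every temperature, and they have the
same exponent at low temperatures. For mass disorder the bounds exclude both a
normal and an insulating phase. For any amount of Gaussian coupling disorder
they show that $\alpha$ varies continuously with $T$ at low temperatures and is
singular at a finite temperature. We know of no earlier proof of either effect
in an oscillator chain. The proofs use the collisions, so the purely
Hamiltonian problem is not settled here.

\section{Model} The Hamiltonian, on a ring of $N$ sites, is
\be
H=\sum_{l=1}^N\Big[\frac{p_l^2}{2m_l}+V_l(r_l)\Big],\qquad
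V_l(r)=\frac{k_l r^2}{2}+\frac{\nu r^4}{4},
\ee
where $r_l$ is the stretch of the bond between particles $l-1$ and $l$, and
$\nu>0$. The masses are independent and identically distributed, bounded above
and away from zero; a binary alloy is an example. The $k_l$ are independent
Gaussian variables of mean $1$ and variance $\sigma^2\ge0$, independent of the
masses. For $\sigma=0$ these are the springs of \cite{DS08}. We write
\be
v_l=p_l/m_l,\qquad w_l=v_l-v_{l-1},\qquad \pi_l=V_l'(r_l),\qquad
\mu_l=\frac{m_lm_{l-1}}{m_l+m_{l-1}},
\ee
and denote by $\A$ the time derivative along the equations of motion
$\dot r_l=w_l$, $\dot p_l=\pi_{l+1}-\pi_l$. Each neighbouring pair also
collides elastically at Poisson times of rate $0<\gamma\le1$. The collision
$R_l$ sends $p_l\to p_l-2\mu_lw_l$ and $p_{l-1}\to p_{l-1}+2\mu_lw_l$, so it
reverses $w_l$. The generator $\A+\gamma\sum_l(R_l-1)$ conserves the total
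stretch, momentum and energy.

In equilibrium at zero pressure all the $r_l$ and $p_l$ are independent, with
weight $e^{-H/T}$ (we set $k_B=1$). Let $\E$ be the average over both this
state and the disorder, and let $\|F\|^2=\E F^2$. With the total mechanical
heat current $\J=-\sum_l\pi_lv_l$, the Green-Kubo conductivity with cutoff time
$1/\lambda$ is
\be
\kappa(\lambda)=\frac1{NT^2}\int_0^\infty e^{-\lambda t}\,\E[\J(t)\J(0)]\,dt .
\ee
As usual \cite{LLP03,BBO}, $\alpha$ is read off with a cutoff of the order of
the sound crossing time, $\lambda=1/N$.

A bond with $k<0$ is a double well with barrier $k^2/4\nu$. Its Arrhenius
factor is $\tau=e^{k^2/4\nu T}$, and we put $\tau=1$ for $k\ge0$. The Gaussian
tail of $k$ gives ${\rm Prob}(\tau>L)=L^{-\theta+o(1)}$, where
\be
\theta=T/T_g,\qquad T_g=\sigma^2/2\nu .
\ee
For $\sigma=0$ we read $\theta=\infty$ and $L^{-\theta}=0$. Our result is the
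following.

{\bf Theorem.} {\it Let
\be
\alpha_-=\min\Big\{\frac14,\frac{T}{T+T_g}\Big\},\qquad
\alpha_+=\min\Big\{\frac12,\frac{T}{T+T_g}\Big\}.
\ee
For every $T>0$ and $\epsilon>0$ there is a constant $C$ such that, for all
$0<\gamma\le1$, $0<\lambda\le1/C$ and $N\ge1/\lambda$,
\be
C^{-1}\gamma\,\lambda^{-\alpha_-+\epsilon}\le\kappa(\lambda)\le
C\gamma^{-1}\lambda^{-\alpha_+-\epsilon}.
\label{main}
\ee
In particular $\kappa(1/N)=N^{T/(T+T_g)+o(1)}$ for $T\le T_g/3$.}

We first give the heuristic picture, which is not used in the proof. A sound
wave of wavelength $L$ is damped mainly by the double wells that flip about
once per period. These have $\tau\approx L$ and density $L^{-\theta}$, so the
damping rate is $L^{-1-\theta}$. This is the relaxational absorption of glasses
described by Gilroy and Phillips \cite{GP81}, and the exponential barrier
distribution is that of the trap model \cite{trap}. The waves that survive for
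a time $1/\lambda$ have $L>\lambda^{-1/(1+\theta)}$, and they give
$\kappa\approx1/(\lambda L)=\lambda^{-\theta/(1+\theta)}$. The model contains no
flipping rate, since collisions never move a particle. The proof must therefore
extract the activated motion from the Hamiltonian dynamics.

\section{Variational estimates} We use a resolvent method of the kind employed
in \cite{LQSY,BG14,BO11}. Let $h=[\lambda-\A-\gamma\sum_l(R_l-1)]^{-1}\J$ and
\be
\D(g)=\lambda\|g\|^2+\frac\gamma2\sum_z\|g-R_zg\|^2,
\ee
with associated bilinear form $\D(g,h)$. Since $\A$ is antisymmetric and each
$R_z$ is a measure-preserving involution,
\be
\E[g\J]=\D(g,h)+\E[h\,\A g],\qquad \D(h)=\E[h\J]=NT^2\kappa .
\label{res}
\ee
The Hamiltonian flow exists for all times, so this applies to any $C^1$
function $g$ with $g$ and $\A g$ square integrable. All our trial functions are
of this kind. Define the {\it cost} of an observable $F$ by
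\be
\C(F)=\frac{\gamma\,(\E[Fh])^2}{N\D(h)}.
\ee
Then $\C^{1/2}$ obeys the triangle inequality, and $\C(\J)=\gamma T^2\kappa$.
Call $F$ {\it odd at $z$} if $R_zF=-F$; in that case
$\E[Fh]=\frac12\E[F(h-R_zh)]$. The Cauchy-Schwarz inequality and
Eq.~(\ref{res}) give
\be
\C(F)\le\frac{\|F\|^2}{N\lambda},\qquad
\C\Big(\sum_zF_z\Big)\le\frac1{2N}\sum_z\|F_z\|^2,\qquad
\C(\A g)\le\frac{\D(g)}N,
\label{basic}
\ee
where each $F_z$ is odd at $z$, and $\E[g\J]=0$.

Fix a small $\delta>0$. Below, $L\le1/\lambda$ is a large length, and
$a\lesssim b$ means $a\le CL^{c\delta}b$. Here $c$ is an absolute constant,
and $C$ does not depend on $L,N,\lambda,\gamma$. Unless stated otherwise, norms
are estimated at fixed masses, uniformly in them. The sites then carry
independent variables $(k_l,r_l,p_l)$.

We say that $F_l$ is {\it anchored at $l$} if, for a common $d\le CL^\delta$,
it is a sum of functions of at most $d$ sites each, and its average over the
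sites in $[l,l+d)$ vanishes. Expand such functions in orthogonal components
indexed by sets of sites \cite{hoeff}. Every component of $F_l$ has at most $d$
sites, one of them in $[l,l+d)$. A given set can thus occur for at most $d^2$
values of $l$, and $\|\sum_lF_l\|^2\le d^2\sum_l\|F_l\|^2$. A given component
is affected by at most $2d$ collisions, so also
$\D(\sum_lF_l)\le Cd\,\|\sum_lF_l\|^2$. With Eq.~(\ref{basic}) this yields
three rules.

(A) If the $F_l$ are anchored at $l$, then
$\C(\sum_lF_l)\lesssim\lambda^{-1}\max_l\|F_l\|^2$.

(B) If $F_{l,j}$ is odd at $l+j$ and anchored at $l$, then
$\C(\sum_{l,j}F_{l,j})\lesssim\max_l\sum_j\|F_{l,j}\|^2$. Anchoring is not
needed if $j$ takes only $O(L^\delta)$ values.

(C) If $g_l$ is anchored at $l$ and $\E[g_l\J]=0$, then
$\C(\A\sum_lg_l)\lesssim\max_l\|g_l\|^2$.

Since $\J$ is a sum of one-site terms, $\E[g_l\J]=0$ whenever $g_l$ is a
product of two centered functions of disjoint sets of sites.

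\section{A single bond} At fixed $k$, let $\la\cdot\ra$ be the average over $r$
with density $\rho\propto e^{-V/T}$. The letter $P$ stands for any bound of the
form $C(1+|k|+|r|)^C$. Let $r_0\ge0$ minimize $V$, and put
$\rho^*(r)=\rho(\max\{|r|,r_0\})$. Then
\be
\rho\le\rho^*\le\tau\rho,\qquad \rho^*\le C(1+|k|)^C,\qquad
\int_{|r|}^\infty P\rho^*\le P\rho^*(r).
\label{env}
\ee
The second bound holds because $V$ rises by at most $T$ on an interval next to
$r_0$ whose length is an inverse power of $1+|k|$. The third holds because
$\rho^*$ does not increase with $|r|$, and $V'\ge1$ for $r\ge C(1+|k|)$.

For continuous $\phi$ with $\la\phi\ra=0$ we solve Stein's equation
\cite{stein}:
\be
\phi=\pi u-Tu',\qquad u(r)=\frac1{T\rho(r)}\int_r^\infty\phi\rho
=-\frac1{T\rho(r)}\int_{-\infty}^r\phi\rho .
\label{stein}
\ee
Integration by parts gives $\la u\ra=\la r\phi\ra/T$. If $\phi$ is odd in $r$,
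then $u$ is even. We need four facts.

(i) If $|\phi|\le P\rho^*/\rho$, then by Eq.~(\ref{env}) the same kind of bound
holds for $u$ and $u'$. A function in this class has a mean bounded by a power
of $1+|k|$, and a mean square bounded by $\tau$ times such a power. The class
is closed under subtracting the mean.

(ii) If $\phi$ is odd, $|\phi|\le P$ and $\int_0^\infty\phi\rho=0$, then
$|u|+|u'|\le P$. For $r\ge r_0$ this is (i). For $0\le r\le r_0$, write
$u=-(T\rho)^{-1}\int_0^r\phi\rho$ and note that $\rho$ increases on $[0,r_0]$.

(iii) Fix a smooth, odd, nondecreasing function $S(r)$ that equals
${\rm sign}\,r$ for $|r|\ge1$. It records which well is occupied. As
$V(1)\ge-|k|/2$, we have for large $\tau$
\be
\la S'\ra+\la S'^2\ra+\la1-|S|\ra\le C\rho(1)\le e^{C|k|}/\tau .
\label{spin}
\ee

(iv) Let $\chi(k)$ be the indicator of $L/2<\tau\le L$. There
$|k|=\sqrt{4\nu T\ln L}\,(1+o(1))$, so for $\sigma>0$ and fixed $b$ and $C$ the
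Gaussian density gives
\be
\E[\chi\,e^{C|k|}\tau^b]=L^{b-\theta+o(1)}.
\label{tail}
\ee
Averages over $\tau\le L$ or $\tau>L$ follow by summing over such windows.

\section{Equilibration of a bond} The main step shows that a function of one
bond, multiplied by a long wave $\Phi_l$, can be replaced by block averages at
a cost linear in $\tau$. Replacements of this type are known as
Boltzmann-Gibbs principles \cite{GJ14}. The difficulties here are that the
noise does not act on the $r_l$ and that the barriers are unbounded.

{\bf Lemma.} {\it Let $M\le L\le M^2$. Let
$\phi(k,r)=\phi^{\rm reg}+\phi^{\rm act}$, with both parts odd and continuous
in $r$, and $\E[r\phi]=0$. Suppose that the solution of Eq.~(\ref{stein}) for
$\phi^{\rm reg}$ obeys $|u^{\rm reg}|+|{u^{\rm reg}}'|\le B(k)P$, and that
$|\phi^{\rm act}|\le B(k)P\,\one_{\tau\le L}$. Put
\be
X=\E[B^2e^{|k|}],\qquad Y=\E[B^2e^{|k|}\tau\one_{\tau\le L}]\le LX .
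\ee
Let $\Phi_l$ be a sum of smooth centered one-site functions. Suppose that
neither $\Phi_l$ nor $\A\Phi_l$ involves a site of $[l-1,l+4M]$, and that
$\|\Phi_l\|^2+M^2\|\A\Phi_l\|^2\lesssim1/L$. Then there are functions
$\zeta_l$ of the sites in $[l,l+4M]$, anchored at $l$, such that, with
$\phi_l=\phi(k_l,r_l)$,}
\be
\|\zeta_l\|^2\lesssim\frac XM,\qquad
\C\Big(\sum_l(\phi_l-\zeta_l)\Phi_l\Big)\lesssim\frac{Y+MX}L .
\label{lemma}
\ee

{\it Proof.} We begin by defining the block variables. For an integer $n\ge1$
choose a profile $\psi^n_j$, $j\ge0$, with
\be
\psi^n_j=1\ \ (j\le n),\qquad \psi^n_j=0\ \ (j\ge4n),\qquad
|\psi^n_j-\psi^n_{j-1}|\le C/n,\qquad \sum_jm_{l+j}\psi^n_j=0 .
\ee
For instance, let it fall linearly to zero at $j=2n$, and add a negative tent
on $[2n,4n]$ whose depth is fixed by the last condition. With
$e_z=\mu_zw_z^2-T$, put
\be
\Pi_n=\sum_{j\ge0}\psi^n_jp_{l+j},\qquad
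\bar\pi_n=\sum_{j\ge1}(\psi^n_{j-1}-\psi^n_j)\pi_{l+j},\qquad
\bar e_n=\sum_{j\ge1}(\psi^n_{j-1}-\psi^n_j)e_{l+j}.
\ee
The block averages $\bar\pi_n$ and $\bar e_n$ are centered, involve only sites
in $[l+n,l+4n]$, and have squared norm $O(1/n)$. Summation by parts gives
\be
\A\Pi_n=\bar\pi_n-\pi_l,\qquad
\Pi_n=\sum_{0<j<4n}c^n_jw_{l+j},\qquad
e_l-\bar e_n=\sum_{j\ge0}\psi^n_j(e_{l+j}-e_{l+j+1}),
\label{parts}
\ee
where $c^n_j=-\sum_{i<j}m_{l+i}\psi^n_i=O(n)$. Next let $a=\sqrt{\mu_z}\,w_z$,
$b=\sqrt{\mu_{z+1}}\,w_{z+1}$ and $q=-\sqrt{\mu_z\mu_{z+1}}/m_z$. The number
$q$ is bounded away from zero. The collision $R_z$ reverses $a$ and fixes
$b-qa$, while $R_{z+1}$ reverses $b$ and fixes $a-qb$. Hence
\be
e_z-e_{z+1}=q^{-1}\big[\,b(a-qb)-a(b-qa)\,\big]
\label{kin}
\ee
is the sum of a term odd at $z+1$ and a term odd at $z$.

We now derive the basic identity. Let $u$ solve Eq.~(\ref{stein}) for a
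centered function $\varphi$ of bond $l$. Let $Z$ be such that neither $Z$ nor
$\A Z$ involves a site of $[l-1,l+4n]$. The function
$\Pi_n^\perp=\Pi_n-\mu_lw_l$ is fixed by $R_l$, and
$w_l\Pi_n=T+e_l+w_l\Pi_n^\perp$. Computing $\A(u\Pi_nZ)$ we find
\be
\varphi Z=(u\bar\pi_n+u'\bar e_n)Z-\A(u\Pi_nZ)+u\Pi_n\A Z
+u'w_l\Pi_n^\perp Z+u'(e_l-\bar e_n)Z .
\label{step}
\ee
By Eqs.~(\ref{parts}) and (\ref{kin}), the last three terms are sums of terms
odd at sites of $[l,l+4n]$. Suppose that $n\le CL^\delta$ and that $Z$ is
$\Phi_l$ times a bounded number of block averages on disjoint scales of this
order. Then $\|Z\|^2+\|\A Z\|^2\lesssim1/L$, and $u\Pi_nZ$ is anchored. By
rules (B) and (C), the last four terms of Eq.~(\ref{step}), summed over $l$,
have cost
\be
\lesssim\E(u^2+u'^2)/L .
\label{stepcost}
\ee

One application is not enough, because for $\phi^{\rm act}$ the function $u$
has a peak of height about $\tau$ at the top of the barrier. We therefore
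iterate on decreasing scales
\be
n_i=8^{D-i}\lceil M^\delta\rceil,\qquad i=1,\dots,D,\qquad D=\lceil3/\delta\rceil .
\ee
For large $M$ we have $4n_1<M$. First use Eq.~(\ref{step}) with $\varphi=\phi$,
$n=n_1$ and $Z=\Phi_l$. Keep the terms containing $u^{\rm reg}$,
${u^{\rm reg}}'$, $\la u^{\rm act}\ra$ and $\la{u^{\rm act}}'\ra$. To the
centered remainders $u^{\rm act}-\la u^{\rm act}\ra$ and
${u^{\rm act}}'-\la{u^{\rm act}}'\ra$ apply Eq.~(\ref{step}) again, with
$n=n_2$ and with $Z=\bar\pi_{n_1}\Phi_l$ and $Z=\bar e_{n_1}\Phi_l$
respectively. Keep the thermal means and continue in the same way. Each new
block lies closer to $l$ than the earlier ones, so the condition on $Z$ is
always met. By (i), every bond function produced from $\phi^{\rm act}$ is
bounded by $BP\one_{\tau\le L}\,\rho^*/\rho$ and has squared norm $O(Y)$.

After $D$ rounds, up to terms of total cost $\lesssim(X+Y)/L$ by
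Eq.~(\ref{stepcost}), $\phi_l\Phi_l$ has been replaced by
\be
(G\,\bar\pi_{n_1}+G^*\,\bar e_{n_1}+\zeta')\,\Phi_l .
\ee
Each of the $2^D$ terms in $\zeta'$ is a centered bond function times $D$
independent block averages. Thus $\zeta'$ is anchored, and
$\|\zeta'\|^2\le CYM^{-3}\le CX/M$. The coefficients are
\be
G=u^{\rm reg}+\la u^{\rm act}\ra+\cdots,\qquad G^*={u^{\rm reg}}'+\cdots,
\ee
where we used $\la{u^{\rm act}}'\ra=0$. Each omitted term is a function of
$k_l$, bounded by $B$ times a power of $1+|k_l|$, multiplied by one or more
block averages on the scales $n_2,n_3,\dots$. So $G$ and $G^*$ involve only
sites in $[l,l+4n_2]$ and have squared norm $O(X)$. Both are centered, because
$\E G=\E[r\phi]/T=0$ and ${u^{\rm reg}}'$ is odd. The factor $\tau$ no longer
appears in them.

It remains to move the outermost block from the scale $n_1$ to the scale $M$.
The profiles $\psi^{n_1}$ and $\psi^M$ agree for $j\le n_1$. Hence
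$\tilde\Pi=\Pi_{n_1}-\Pi_M$ is a combination of the $w_{l+j}$ with
$n_1<j<4M$, with coefficients $O(M)$. It is centered, and
$\|\tilde\Pi\|^2\le CM$. By Eq.~(\ref{parts}),
\be
G(\bar\pi_{n_1}-\bar\pi_M)\Phi_l=\A(G\tilde\Pi\Phi_l)
-\tilde\Pi\Phi_l\,\A G-G\tilde\Pi\,\A\Phi_l .
\ee
The first term costs $\lesssim MX/L$ by (C). For the second, note that
$\A u^{\rm reg}$, $\A\pi_z$ and $\A e_z$ are each a relative velocity ($w_l$ or
$w_z$) times a function of the stretches. Different blocks involve different
momenta. Therefore $\A G$ is a sum of terms odd at sites of $[l,l+4n_2]$, each
of squared norm $O(X)$, and (B) gives the cost $\lesssim MX/L$. In the third
term we expand $\tilde\Pi$ in the $w_{l+j}$. The resulting odd terms are
anchored through $G$, and (B) gives $\lesssim M^3X\|\A\Phi_l\|^2\lesssim MX/L$.
Finally,
\be
G^*(\bar e_{n_1}-\bar e_M)\Phi_l=G^*\Phi_l\sum_{n_1<j<4M}
(\psi^M_j-\psi^{n_1}_j)(e_{l+j}-e_{l+j+1})
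\ee
consists, by Eq.~(\ref{kin}), of $O(M)$ odd terms anchored through $G^*$. It
also costs $\lesssim MX/L$. The lemma follows with
$\zeta_l=G\bar\pi_M+G^*\bar e_M+\zeta'$. $\square$

\section{Upper bound} We split the current according to wavelength. Let
$Q(t)=\max\{0,1-|t-2|\}$, and for $L=1,2,4,\dots$ put
\be
\bar v_l^L=\frac{\sum_jQ(j/L)\,p_{l+j}}{\sum_jQ(j/L)\,m_{l+j}},\qquad
\J_L=-\sum_l\pi_l\bar v^L_l,\qquad \Phi_l=\bar v^L_l-\bar v^{2L}_l .
\ee
Since $\bar v_l^1=v_{l+2}$, Eq.~(\ref{basic}) gives $\C(\J-\J_1)\le C$. Rule (A)
gives $\C(\J_L)\lesssim1/(\lambda L)$. As $\Phi_l$ is the difference of two
weighted means of velocities,
\be
\Phi_l=\sum_{L<j<6L}b_{l,j}\,w_{l+j},\qquad |b_{l,j}|\le1 .
\label{wave}
\ee
Rule (B) applied to $\J_L-\J_{2L}=-\sum_l\pi_l\Phi_l$ then shows that
\be
\C(\J_L-\J_{2L})\lesssim L .
\label{noise}
\ee
This is the damping caused by the collisions alone.

For $\theta<1$ the double wells give a better bound. Let $\chi_l=\chi(k_l)$,
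$S_l=S(r_l)$ and
\be
g=\sum_l\chi_lS_l\sum_jb_{l,j}r_{l+j},\qquad
\A g=\sum_l\chi_lS_l\Phi_l+\sum_l\chi_lS'_lw_l\sum_jb_{l,j}r_{l+j}.
\ee
The function $g$ does not contain the momenta. Thus $\E[g\J]=0$ and
$\D(g)=\lambda\|g\|^2\lesssim N\lambda L^{1-\theta}\le NL^{-\theta}$. The $l$th
term of the last sum in $\A g$ is odd at $l$. By Eqs.~(\ref{spin}) and
(\ref{tail}), its squared norm is at most
$CL\,\E[\chi S'^2]\lesssim L^{-\theta}$. Equation~(\ref{basic}) now gives
\be
\C\Big(\sum_l\chi_lS_l\Phi_l\Big)\lesssim L^{-\theta}.
\label{flip}
\ee

The lemma relates this quantity to the heat current. Take $M=L/8$ and
\be
\phi^{\rm act}=\chi S,\qquad \phi^{\rm reg}=-\xi\pi,\qquad
\xi=\E[\chi\,rS]/T=L^{-\theta+o(1)} .
\ee
Then $\E[r\phi]=0$, because $\la r\pi\ra=T$, and $u^{\rm reg}=-\xi$. We may take
$B=\chi+\xi$, so that $X\lesssim L^{-\theta}$. The coefficients of the momenta
in $\Phi_l$ are $O(1/L)$ and have increments $O(1/L^2)$. Hence
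$\|\Phi_l\|^2\le C/L$ and $\|\A\Phi_l\|^2\le C/L^3$, as required. The cost in
Eq.~(\ref{lemma}) is $\lesssim X$. By Eq.~(\ref{wave}) and rule (B), the
remainder $\sum_l\zeta_l\Phi_l$ costs $\lesssim LX/M=8X$. Therefore
$\C(\sum_l(\chi_lS_l-\xi\pi_l)\Phi_l)\lesssim L^{-\theta}$. Combining this with
Eq.~(\ref{flip}) and dividing by $\xi^2$, we obtain
\be
\C(\J_L-\J_{2L})\lesssim L^{\theta}.
\label{wells}
\ee

Let $\theta_1=\min\{\theta,1\}$. We add the square roots of the bounds
(\ref{noise}) or (\ref{wells}) over the scales below $L$; the finitely many
small scales contribute a constant. The result is
\be
\gamma T^2\kappa=\C(\J)\lesssim L^{\theta_1}+\frac1{\lambda L}.
\ee
Choose $L$ within a factor of two of $\lambda^{-1/(1+\theta_1)}$. For small
$\lambda$ this is much less than $1/\lambda\le N$, so all blocks fit on the
ring. Since $\delta$ is arbitrary, the upper bound in Eq.~(\ref{main}) follows.

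\section{Lower bound} We use a nearly conserved bilinear quantity, as in
\cite{quad,BG14}. It must be modified to remove the stretch stored in wells
that are too slow to follow the wave. Let $\theta_0=\min\{\theta,1/3\}$,
$L=\lceil\lambda^{-1/(1+\theta_0)}\rceil$ and $M=\lceil\lambda^{-1/2}\rceil$.
For small $\lambda$ we have $M\ll L\le M^2$ and $L\ll N$. Define
\be
s=r-\one_{\tau>L}\frac{\la|r|\ra}{\la|S|\ra}\,S(r),\qquad \eta=1-s',\qquad
K=\frac T{\E[rs]} .
\ee
By (iii) and (iv), $|s|\le P$ and $\E\eta+\E\eta^2\lesssim L^{-1-\theta}$. Also
$K\to T/\E r^2$ as $L\to\infty$.

Let $W$ be a smooth even function, equal to $1$ on $[-1,1]$ and to $0$ outside
$[-2,2]$. Put $W_L(j)=W(j/L)$ and $U(j)=W_L(j+\frac12)-W_L(j-\frac12)$. The
kernel $U$ is odd and vanishes for $|j|\le L-1$. The trial function and the
associated long waves are
\be
f=\sum_{l,y}W_L(l-y+\tfrac12)\,p_ls_y,\qquad
\Phi_l=\sum_yU(l-y)s_y,\qquad \Psi_l=\sum_yU(y-l)p_y .
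\ee
Both waves have squared norm $O(1/L)$. Independence of the sites, together with
$f-R_zf=2\mu_zw_z\Phi_z$, gives
\be
\E[f\J]=-NT^2(1-\E\eta),\qquad \D(f)\le CN(\lambda L+1/L).
\label{overlap}
\ee
Because $U$ is odd, $\sum_ls_l\Phi_l=\sum_lp_l\Psi_l=0$. With $\bar m=\E m_l$,
summation by parts then yields
\be
\A f=-\sum_l(\pi_l-Ks_l)\Phi_l+\sum_l\Big(1-\frac{m_l}{\bar m}\Big)v_l\Psi_l
-\sum_l\eta_lw_l\sum_yW_L(y-l+\tfrac12)p_y .
\label{Af}
\ee
We estimate the three sums in turn.

For the first, apply the lemma to $\phi=\pi-Ks$, with
\be
\phi^{\rm act}=-Kr\one_{\tau\le L},\qquad
\phi^{\rm reg}=\pi-Ks\one_{\tau>L},\qquad B=1 .
\ee
The choice of $K$ makes $\E[r\phi]=0$. For $\tau>L$ the choice of $s$ makes
$\int_0^\infty s\rho=0$, so (ii) supplies the bound on $u^{\rm reg}$. We have
$X\le C$ and $Y\lesssim1+L^{1-\theta}$. Moreover
$\A\Phi_l=\sum_yU(l-y)(1-\eta_y)w_y$. Summing by parts in the piece without
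$\eta$, we get $\|\A\Phi_l\|^2\lesssim L^{-3}+L^{-2-\theta}$. Since
$M^2\le CL^{1+\theta_0}$, the hypothesis on $\Phi_l$ holds. Rule (A) bounds the
cost of the remainder $\sum_l\zeta_l\Phi_l$ by $1/(\lambda ML)$, up to the usual
factor. The first sum thus costs
\be
\lesssim\frac1L\Big(1+L^{1-\theta}+M+\frac1{\lambda M}\Big).
\ee

For the second sum we count the masses among the independent site variables,
and substitute
\be
v_l=\frac1M\sum_{j=1}^Mv_{l+j}-\sum_{j=1}^M\frac{M-j+1}M\,w_{l+j}.
\ee
All the resulting terms are anchored through $1-m_l/\bar m$, except the one
containing $w_{l+1}$, which needs no anchoring. Rules (A) and (B) give the cost
$\lesssim[M+1/(\lambda M)]/L$.

In the third sum $p_{l-1}$ and $p_l$ have equal coefficients, so the inner sum
is fixed by $R_l$. The $l$th term is therefore odd at $l$, and the cost is at
most $CL\,\E\eta^2\lesssim L^{-\theta}$.

Collecting these estimates,
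\be
\frac{\D(f)}N+\C(\A f)\lesssim\lambda L+L^{-\theta}+\frac{\lambda^{-1/2}}L
\le CL^{-\theta_0},
\label{total}
\ee
where the last step uses $(1-\theta_0)/2\ge\theta_0$. On the other hand,
Eq.~(\ref{res}) with $g=f$ implies
\be
\frac{|\E[f\J]|}N\le T\sqrt\kappa\,
\Big[\sqrt{\D(f)/N}+\sqrt{\C(\A f)/\gamma}\,\Big].
\ee
The left side tends to $T^2$ by Eq.~(\ref{overlap}). Hence
$\gamma L^{\theta_0}\lesssim\kappa$. This is the lower bound in
Eq.~(\ref{main}), and the theorem is proved.

\section{Temperature dependence of conductivity} Fix $\gamma$, and let
$\alpha(T)$ be either the upper or the lower limit of $\ln\kappa(1/N)/\ln N$.
For $\sigma>0$ the theorem gives
\be
\alpha(T)=\frac{2\nu T}{2\nu T+\sigma^2}\quad\mbox{for}\quad
\nu T\le\frac{\sigma^2}6,\qquad
\frac14\le\alpha(T)\le\frac12\quad\mbox{otherwise}.
\ee
Temperature and anharmonicity enter through the product $\nu T$, as the scaling
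relation of \cite{DS08} requires. The exponent is positive at every $T>0$, lies
below $1/3$ for $T<T_g/2$, and approaches the Fourier value $0$ as $T\to0$.

It follows that $\alpha(T)$ is not analytic at some temperature in
$[T_g/3,T_g]$. If it were analytic on that whole interval, it would equal
$T/(T+T_g)$ up to and slightly beyond $T_g$. It would then exceed $1/2$,
contrary to the upper bound.

These conclusions survive when the noise is switched off slowly with the system
size. Equation~(\ref{main}) is uniform in $\gamma$, so they are unchanged for
$\gamma=1/\ln N$, for example. For $\gamma=N^{-b}$ each exponent bound moves by
at most $b$. The exponent then still depends on temperature if $b<1/8$.

\section{Discussion} We have shown that the conduction exponent of a disordered
FPU chain need not be independent of temperature. For the chain with
conservative collisions we proved that (1) mass disorder produces no normal or
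insulating phase at any temperature, in agreement with \cite{DS08};
(2) arbitrarily weak Gaussian disorder in the harmonic couplings gives the exact
exponent $T/(T+T_g)$ for $T\le T_g/3$; and (3) the exponent is then singular at
a finite temperature. In this regime disorder sets the power law itself, and
not merely its prefactor.

Three questions remain open. We expect $\alpha=\alpha_+$ at all temperatures,
which would put the transition exactly at $T_g$. Our lower bound stops at $1/4$
because of the term $\lambda^{-1/2}/L$ in Eq.~(\ref{total}), so this is a
conjecture, and the value of $\alpha$ for $\sigma=0$ is not determined. Second,
the theorem says nothing at $\gamma=0$. Third, it concerns the Green-Kubo
conductivity, and we have not proved that the steady current between heat baths
has the same exponent. The mechanism uses only activated relaxation over
exponentially distributed barriers, which is a standard description of sound
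absorption in glasses \cite{GP81}. A length exponent that rises with
temperature may therefore be worth looking for in thin amorphous wires.

\end{document}
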